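# Energy Minimizing Sections of Sphere Bundles, and Harmonic Maps with Prescribed Singular Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for $n\geqslant4$ every closed subset of an $(n-3)$-plane is the singular set of an energy minimizing map from the Euclidean $n$-ball into a compact smooth Riemannian manifold. In particular, the singular set of a minimizer may be a Cantor set of any Hausdorff dimension in $[0,n-3]$, or contain infinitely many isolated points. The maps are sections of $\mathbb T^n\times S^3\to\mathbb T^n$, and they are made minimizing by the choice of metric on the total space. This metric may be taken arbitrarily $C^\infty$-close to a fixed real analytic one.

*Keywords:* energy minimizing map, singular set, harmonic section, metric of Cheeger-Gromoll type, null Lagrangian.

## 1. Introduction

This paper concerns the question of which closed sets occur as singular sets of energy minimizing maps. Let $B$ be the open Euclidean unit ball of $\mathbb R^n$, and let $(N,h)$ be a compact smooth Riemannian manifold without boundary. A map $u\in W^{1,2}(B,N)$ is *energy minimizing* if no map with the same boundary values has smaller energy:
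$$E(u)=\int_B|du|_h^2 .$$
Its *singular set* $\operatorname{sing}u$ is the complement in $B$ of the largest open set on which $u$ is smooth. We begin by reviewing what is known.

**(1) Dimension.** Schoen and Uhlenbeck [15] proved that $\operatorname{sing}u$ has Hausdorff dimension at most $n-3$, and is discrete when $n=3$. Their theorem does not say whether the dimension must be an integer.

**(2) Structure.** When $n=4$, the target is the round $2$-sphere and the boundary values are smooth, the singular set consists of finitely many points and Hölder continuous curves [9]. In general it is $(n-3)$-rectifiable. This is due to Simon [16] for real analytic targets, and to Naber and Valtorta [12] for smooth ones; the latter also show that its $(n-3)$-measure is locally finite. These theorems allow the singular set to have gaps at every scale, and leave open whether that ever happens. See [8, 17] for background.

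**(3) Examples of minimizers.** The standard singular minimizers are homogeneous maps such as $x/|x|$ [4, 10], and products formed from them. For recent work on isolated conical singularities see [6, 7]. White [19] designed a smooth target for which a minimizer has many tangent maps at one point. In all these examples the singular set itself is elementary.

**(4) Prescribed singularities in other problems.** Weakly harmonic maps can have a prescribed singular point [13], or be everywhere discontinuous [14], but these constructions give up the minimizing property. Simon [18] realized arbitrary closed subsets of a linear subspace as singular sets of stable minimal hypersurfaces, for smooth metrics near the Euclidean one. Liu [11] constructed area minimizing submanifolds of higher codimension with fractal singular sets. To our knowledge there has been no corresponding result for energy minimizing maps.

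Our approach comes from the work of Benyounes, Loubeau and Wood [2] on harmonic sections. They replace the constraint that a section has constant length by a change of metric on the total space. For the right parameter in their family of metrics of Cheeger-Gromoll type, the constrained harmonic sections remain harmonic when the constraint is dropped, and sections with zeroes are now admitted alongside them. They then find examples by fixing a trial section and solving for the metric.

We apply this idea twice. First we choose a rotationally symmetric metric $k$ on the fibre $S^3$ for which the constrained singular map $(x/|x|,0)$ and its smoothings
$$\frac{(x,\lambda)}{\sqrt{|x|^2+\lambda^2}},\qquad x\in\mathbb R^3,\ \lambda>0, \tag{1-1}$$
are all minimizing. Next we let $\lambda$ depend on the remaining variables and vanish exactly on a given closed set, and we solve for a horizontal metric which makes the resulting section minimizing.

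Let $\mathbb T^n=\mathbb R^n/(8\mathbb Z)^n$, and let $h_0$ be the product of its flat metric with $k$. This metric is real analytic. Write $z=(x,y)\in\mathbb R^3\times\mathbb R^{n-3}$.

**Theorem A.** *Let $n\geqslant4$ and let $K\subset\mathbb R^{n-3}$ be any closed set. Every $C^\infty$-neighbourhood of $h_0$ contains a smooth metric $h$ on $N=\mathbb T^n\times S^3$ for which there is a map $u(z)=(z,\sigma(z))$ in $W^{1,2}(B,N)$ such that:*

(a) *$u$ is the unique minimizer of energy among maps $B\to(N,h)$ with its boundary values;*

(b) *$\operatorname{sing}u=B\cap(\{0\}\times K)$;*

(c) *at each singular point $z_0$ the tangent map is unique, and equals $z\mapsto(z_0,(x/|x|,0))$.*

*If $K$ lies in the open unit ball then the boundary values of $u$ are smooth.*

By (1), neither the codimension $3$ nor the condition $n\geqslant4$ can be improved. The singular set need not lie in a single plane:

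**Theorem B.** *Let $n\geqslant4$, and let $S$ be a finite union of relatively closed subsets of $B$, each contained in an affine $(n-3)$-plane. Then $S$ is the singular set of an energy minimizing map from $B$ into a compact smooth Riemannian manifold.*

The closest earlier work is [18]. From it we take the device of opening a cylindrical singularity along necks whose size vanishes to infinite order on $K$, and absorbing the error into a metric. The main additional difficulty is to prove minimality. In codimension $3$ a translate of $x/|x|$ lies at finite Dirichlet distance from it and is equally efficient, so the energy is not coercive in the usual norm. In §2 we calibrate the maps (1-1) by Lin's null Lagrangian [10]; null Lagrangians were also used for rotationally symmetric metrics in [5]. In §3 we find a second null Lagrangian, which yields a weighted coercivity inequality for all competitors (Lemma 3.2, Theorem 3.4). The section is constructed in §4, the theorems are proved in §5, and §6 lists examples.

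Our metrics $h$ are not real analytic, and we do not know whether Theorem A holds for analytic targets.

## 2. The Fibre Metric and its Energy Functional

Write $V=(V',V^4)\in\mathbb R^3\times\mathbb R$, and let $e_1,\dots,e_4$ be the standard basis. For $\nu\in S^3$ let $P_\nu$ be the orthogonal projection onto $\nu^\perp$. Unmarked norms and dot products are Euclidean. For $q>0$ define a metric on $S^3$ by:
$$k_q(V,V)=|V|^2-(1-q)\,|\nu'\times V'|^2,\qquad V\in\nu^\perp .$$

**Remark 2.1.** In the coordinate $X=\nu'/\nu^4$ on either open hemisphere:
$$k_q=\frac{|dX|^2+q\,|X\times dX|^2}{(1+|X|^2)^2}.$$
These are the fibre metrics $h_{2,q}$ of [2], with the cross product in place of the dot product. The equator is totally geodesic for all $q$, whereas the maps (1-1) are harmonic only for $q=1/2$.

From now on $k=k_{1/2}$. Thus $\frac12|V|^2\leqslant k(V,V)\leqslant|V|^2$, and in polar coordinates $\nu=(\omega\sin s,\cos s)$:
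$$k=ds^2+\tfrac12(1-\cos^4s)\,|d\omega|^2. \tag{2-1}$$
The *vertical energy* $E^v(\nu)$ of a section $z\mapsto(z,\nu(z))$ is the energy of $\nu\colon B\to(S^3,k)$.

For triples $A=(A_1,A_2,A_3)$ and $M$ of vectors in $\mathbb R^4$, and $U\in\mathbb R^4$, define:
$$D(A,M)=\frac12\sum_{i,j=1}^3\bigl(A_i^iM_j^j-A_i^jM_j^i\bigr),\qquad G_U(A)^i=\frac12\sum_{j=1}^3\bigl(U^iA_j^j-U^jA_j^i\bigr),$$
so that $G_U(A)\in\mathbb R^3$. Abbreviate $D(A)=D(A,A)$. If $v\in\mathbb R^3$ and $v\otimes U$ is the triple $(v_iU)$, then:
$$D(v\otimes U)=0,\qquad D(A,v\otimes U)=v\cdot G_U(A). \tag{2-2}$$
For smooth $U\colon\mathbb R^n\to\mathbb R^4$ we have:
$$\operatorname{div}_xG_U(\nabla_xU)=D(\nabla_xU). \tag{2-3}$$
By mollification, (2-3) holds in distributions for $U\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$, as does the Leibniz rule for the product of $G_U(\nabla_xU)$ with a function of the same class. In particular $\int_BD(\nabla_x\nu)$ depends only on the boundary values of $\nu$.

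For triples $A,M$ in $\nu^\perp$ put:
$$Q_\nu(A)=\sum_{i=1}^3k(A_i,A_i)-D(A),\qquad S_\nu(M,A)=\sum_{i=1}^3\bigl(G_\nu(A)^iM_i-G_\nu(M)^iA_i\bigr),$$
and let $I_\nu=(P_\nu e_1,P_\nu e_2,P_\nu e_3)$.

**Lemma 2.2.**

(i) *$Q_\nu\geqslant0$, and $Q_\nu(A+tI_\nu)=Q_\nu(A)$ for all $t\in\mathbb R$.*

(ii) *$|S_\nu(M,A)|\leqslant C\bigl(Q_\nu(M)^{1/2}|A|+|M|\,Q_\nu(A)^{1/2}\bigr)$, for an absolute constant $C$.*

*Proof.* By $SO(3)$-invariance we may take $\nu=(e_3\sin s,\cos s)$. Put $c=\cos s$ and $m=(ce_3,-\sin s)$, and write $A_i=a_{i1}e_1+a_{i2}e_2+a_{i3}m$. Then:
$$k(A_i,A_i)=\tfrac12(1+c^2)(a_{i1}^2+a_{i2}^2)+a_{i3}^2,$$
$$D(A)=a_{11}a_{22}-a_{12}a_{21}+c\bigl(a_{33}(a_{11}+a_{22})-a_{13}a_{31}-a_{23}a_{32}\bigr).$$
With $t_A=\frac12(a_{11}+a_{22})$ it follows that:
$$\begin{aligned}Q_\nu(A)={}&(a_{33}-ct_A)^2+\tfrac14(2+c^2)(a_{11}-a_{22})^2+\tfrac12(a_{12}+a_{21})^2\\&+\tfrac12c^2(a_{12}^2+a_{21}^2)+\tfrac12\sum_{i=1}^2\bigl(a_{3i}^2+a_{i3}^2+(a_{i3}+ca_{3i})^2\bigr).\end{aligned} \tag{2-4}$$

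(i) By (2-4), $Q_\nu$ is non-negative. It vanishes on $I_\nu$, whose matrix is $\operatorname{diag}(1,1,c)$, so $I_\nu$ lies in its kernel.

(ii) We have $G_\nu(A)=\sin s\,(-\frac12a_{31},-\frac12a_{32},t_A)$. By (2-4) the terms $i=1,2$ of $S_\nu(M,A)$ therefore satisfy the bound. The remaining term is $\sin s\,(t_AM_3-t_MA_3)$, and:
$$t_AM_3-t_MA_3=t_A(M_3-ct_Mm)-t_M(A_3-ct_Am).$$
By (2-4) again, $|A_3-ct_Am|^2\leqslant2Q_\nu(A)$, and likewise for $M$. $\square$

**Remark 2.3.** For the maps (1-1) with constant $\lambda\geqslant0$, the triple $\nabla_x\nu$ is a multiple of $I_\nu$. By Lemma 2.2 (i) and (2-3) they all minimize $E^v$.

## 3. The First Variation, and a Comparison Inequality

Let $r=|x|$, and let $\Lambda\colon\mathbb R^n\to[0,1]$ be Lipschitz with $|\nabla\Lambda|\leqslant1$. Define:
$$F=(x,\Lambda),\qquad\rho=|F|,\qquad\sigma=F/\rho,\qquad Z=\{\rho=0\}. \tag{3-1}$$
We assume that $\Lambda$ is smooth off $Z$. Since $\nabla\sigma=P_\sigma\nabla F/\rho$ and $\rho\geqslant r$, we have $\sigma\in W^{1,2}_{\rm loc}$. The failure of $\sigma$ to have the form (1-1) is measured by:
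$$\mu=\frac{|\nabla_x\Lambda|+|\nabla\Lambda|^2}{\rho^2}.$$
In this section constants depend only on $n$.

Let $\nu\in W^{1,2}(B,S^3)$ have the same boundary values as $\sigma$, and extend it by $\sigma$ outside $B$. We abbreviate:
$$c=\nu\cdot\sigma,\qquad\theta=\sqrt{1-c^2},\qquad Y=P_\nu F=F-c\rho\,\nu,$$
$$A=\nabla_x\nu,\qquad M=P_\nu\nabla_xY=P_\nu\nabla_xF-c\rho A,\qquad\Gamma=\bigl(|M|^2+|Y|^2|A|^2\bigr)^{1/2}.$$
Thus $|Y|=\rho\theta$, and $Y=0$ outside $B$. We also put:
$$H=\nabla\nu\mp\rho^{-1}P_\nu\nabla F,$$
with the upper sign where $c\geqslant0$ and the lower sign where $c<0$. Its $x$- and $y$-parts are denoted $H_x$ and $H_y$.

Every pointwise inequality below is unchanged when $(\nu,\nabla\nu)$ is replaced by $(-\nu,-\nabla\nu)$ at a point where $c<0$. In proving them we may therefore assume $c\geqslant0$, in which case:
$$1-c\leqslant\theta^2,\qquad|\nu-\sigma|\leqslant\sqrt2\,\theta .$$
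For example, $\rho H_x=(1-c)\rho A-M$, and so:
$$\rho\,|H_x|\leqslant\sqrt2\,\Gamma. \tag{3-2}$$

**Lemma 3.1.** *The vector field $J=G_Y(\nabla_xY)+|Y|^2G_\nu(A)$ satisfies $|J|\leqslant C\rho\,\theta\,\Gamma$ and:*
$$\operatorname{div}_xJ\geqslant\tfrac14\Gamma^2-C\rho^2Q_\nu(H_x)-C|\nabla\Lambda|^2\theta^2 .$$

*Proof.* Since $Y\cdot\nu=0$ we have $\nabla_xY=M-v\otimes\nu$, where $v_i=Y\cdot A_i$. This gives the bound on $|J|$. By (2-2) and (2-3):
$$\operatorname{div}_xG_Y(\nabla_xY)=D(M)-2\sum_i(Y\cdot A_i)\,G_\nu(M)^i,$$
$$\operatorname{div}_x\bigl(|Y|^2G_\nu(A)\bigr)=|Y|^2D(A)+2\sum_i(Y\cdot M_i)\,G_\nu(A)^i .$$
Therefore:
$$\operatorname{div}_xJ=D(M)+|Y|^2D(A)+2\,Y\cdot S_\nu(M,A).$$
Put $\mathcal Q=Q_\nu(M)+|Y|^2Q_\nu(A)$. On triples in $\nu^\perp$ we have $D\geqslant\frac12|\cdot|^2-Q_\nu$, so by Lemma 2.2 (ii):
$$\operatorname{div}_xJ\geqslant\tfrac12\Gamma^2-\mathcal Q-C\,\Gamma\mathcal Q^{1/2}\geqslant\tfrac14\Gamma^2-C\mathcal Q .$$
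Finally, where $c\geqslant0$:
$$M=(1-c)P_\nu\nabla_xF-c\rho H_x,\qquad|Y|A=\theta P_\nu\nabla_xF+\rho\theta H_x,$$
and $P_\nu\nabla_xF=I_\nu+\nabla_x\Lambda\otimes P_\nu e_4$. By Lemma 2.2 (i) the multiples of $I_\nu$ do not contribute to $\mathcal Q$. Hence $\mathcal Q\leqslant C\rho^2Q_\nu(H_x)+C|\nabla\Lambda|^2\theta^2$. $\square$

**Lemma 3.2.** *There are constants $a\in(0,\frac14]$, $\varepsilon_1>0$ and $C_1$ such that if $|\nabla\Lambda|\leqslant\varepsilon_1$ on $B$ then:*
$$\int_B\rho^{-a}(\Gamma^2+\theta^2)\leqslant C_1\int_BQ_\nu(H_x).$$

*Proof.* Let $0<a\leqslant\frac14$ and $t>0$, and put $w=(\rho+t)^{-a}$. Then $|\nabla w|\leqslant2aw/\rho$. Since $Y\cdot\partial_iY=Y\cdot M_i$, we have $\bigl|\nabla_x|Y|\bigr|\leqslant|M|$. Hardy's inequality in $\mathbb R^3$, applied to $w^{1/2}|Y|$ and integrated in $y$, gives (with $L^2$ norms):
$$\|w^{1/2}\theta\|\leqslant\bigl\|w^{1/2}|Y|/r\bigr\|\leqslant2\|w^{1/2}M\|+2a\|w^{1/2}\theta\|.$$
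Therefore:
$$\int_Bw\,\theta^2\leqslant16\int_Bw\,\Gamma^2. \tag{3-3}$$
Now multiply the inequality of Lemma 3.1 by $w$ and integrate by parts, noting that $J=0$ outside $B$:
$$\frac14\int_Bw\,\Gamma^2\leqslant C\int_Bw\rho^2Q_\nu(H_x)+C\varepsilon_1^2\int_Bw\,\theta^2+Ca\int_Bw\,\theta\,\Gamma .$$
All these integrals are finite, and $C$ is independent of $a$, $\varepsilon_1$ and $t$. By (3-3) we may fix $a$ and $\varepsilon_1$ so small that the last two terms together are at most $\frac18\int_Bw\,\Gamma^2$. On $B$ we have $\rho\leqslant2$, so $w\rho^2\leqslant4$. The result follows from (3-3) on letting $t\to0$. $\square$

We next compare $E^v(\nu)-E^v(\sigma)$ with the first variation. Define the quadratic form:
$$\widehat Q_\nu(\nabla\nu)=Q_\nu(\nabla_x\nu)+\sum_jk(\partial_{y_j}\nu,\partial_{y_j}\nu),$$
and write $L(\nu)=\widehat Q_\nu(\nabla\nu)$. By (2-3):
$$E^v(\nu)-E^v(\sigma)=\int_B\bigl(L(\nu)-L(\sigma)\bigr). \tag{3-4}$$
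As variation field we take:
$$\xi=c\,P_\sigma\nu=c\nu-c^2\sigma .$$
It is orthogonal to $\sigma$, is even in $\nu$, and belongs to $W^{1,2}_0(B)\cap L^\infty$. Let $L'(\xi)$ be the pointwise derivative of $L(\sigma_t)$ at $t=0$, where $\sigma_t=(\sigma+t\xi)/|\sigma+t\xi|$.

**Lemma 3.3.** $\quad L(\nu)-L(\sigma)-L'(\xi)\geqslant Q_\nu(H_x)-C\mu\,(\Gamma^2+\theta^2).$

*Proof.* Assume $c\geqslant0$. Put $b(\nu)=\rho^{-1}\nabla\Lambda\otimes P_\nu e_4$ and $\beta(\nu)=\widehat Q_\nu(b(\nu))$. By Lemma 2.2 (i):
$$L(\nu)=\widehat Q_\nu(H)+2\widehat Q_\nu(H,b(\nu))+\beta(\nu). \tag{3-5}$$
The same formula holds for $\sigma_t$, and $H$ vanishes when $\nu=\sigma$. Hence:
$$L(\sigma)=\beta(\sigma),\qquad L'(\xi)=2\widehat Q_\sigma(\dot H,b(\sigma))+d\beta_\sigma(\xi), \tag{3-6}$$
where, writing $f_\alpha=\partial_\alpha F/\rho$ for $1\leqslant\alpha\leqslant n$:
$$\dot H_\alpha=P_\sigma\partial_\alpha\xi+(f_\alpha\cdot\sigma)\,\xi .$$
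Substituting $\partial_\alpha\sigma=P_\sigma f_\alpha$ and $\partial_\alpha\nu=H_\alpha+P_\nu f_\alpha$ yields:
$$\begin{aligned}\dot H_\alpha={}&cP_\sigma H_\alpha+(\sigma\cdot H_\alpha)P_\sigma\nu+c(1-c)P_\sigma f_\alpha\\&+\bigl((1-c)\,f_\alpha\cdot(\sigma+\nu)+c\,f_\alpha\cdot(\sigma-\nu)\bigr)P_\sigma\nu .\end{aligned}$$
Now $|P_\sigma\nu|=\theta$, and $|\sigma\cdot H_\alpha|\leqslant\theta|H_\alpha|$ because $H_\alpha\perp\nu$. Therefore:
$$|\dot H_\alpha-H_\alpha|\leqslant C\bigl(\theta|H_\alpha|+\theta^2|f_\alpha|\bigr).$$
In the $x$-directions $|f_\alpha|\leqslant2/\rho$, and in the $y$-directions $|f_\alpha|\leqslant\mu^{1/2}$. The form $\widehat Q_\nu$ has coefficients polynomial in $\nu$, and does not mix these two sets of directions. The $x$- and $y$-parts of $b$, together with their $\nu$-derivatives, are bounded by $C\rho\mu$ and $C\mu^{1/2}$ respectively. It follows that:
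$$\bigl|\widehat Q_\nu(H,b(\nu))-\widehat Q_\sigma(\dot H,b(\sigma))\bigr|\leqslant C\bigl(\mu\,\theta\rho|H_x|+\mu^{1/2}\theta|H_y|+\mu\,\theta^2\bigr).$$
Furthermore $\beta$ is a polynomial in $\nu$ with coefficients bounded by $C\mu$, and $|\nu-\sigma-\xi|\leqslant2\theta^2$. Hence:
$$|\beta(\nu)-\beta(\sigma)-d\beta_\sigma(\xi)|\leqslant C\mu\,\theta^2 .$$
Subtract (3-6) from (3-5). Since $\widehat Q_\nu(H)\geqslant Q_\nu(H_x)+\frac12|H_y|^2$, the result follows from (3-2) and Young's inequality. $\square$

Off $Z$, let $T$ be the Euler-Lagrange expression of $E^v$ at $\sigma$. That is, $T\perp\sigma$, and the first variation along any variation field $\eta$ compactly supported off $Z$ is $\int T\cdot\eta$.

**Theorem 3.4.** *There are constants $\varepsilon_0,c_0>0$ with the following property. If $T$ is bounded and $\rho^a\mu\leqslant\varepsilon_0$ on $B\smallsetminus Z$, then every $\nu\in W^{1,2}(B,S^3)$ with the boundary values of $\sigma$ satisfies:*
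$$E^v(\nu)\geqslant E^v(\sigma)+\int_B(T\cdot\nu)(\sigma\cdot\nu)+c_0\int_B\theta^2 .$$

*Proof.* Let $\zeta_t(r)$ be a cut-off function vanishing for $r\leqslant t$ and equal to $1$ for $r\geqslant2t$, with $|\nabla\zeta_t|\leqslant C/t$. The null Lagrangian $D$ does not contribute to the first variation, and $Z\subset\{r=0\}$, so:
$$\int_BL'(\zeta_t\xi)=\int_B\zeta_t\,T\cdot\xi .$$
Now $L'(\xi)$ is linear in $\xi$ and $\nabla\xi$, with coefficients $O(r^{-2})$ and $O(r^{-1})$ respectively, and $\int_Br^{-1}|\nabla\zeta_t|=O(t)$. Letting $t\to0$:
$$\int_BL'(\xi)=\int_BT\cdot\xi=\int_B(T\cdot\nu)(\sigma\cdot\nu).$$
On $B$ we have $|\nabla\Lambda|^2\leqslant\rho^2\mu\leqslant4\varepsilon_0$, so Lemma 3.2 applies if $\varepsilon_0$ is small. Together with (3-4) and Lemma 3.3 it gives:
$$E^v(\nu)-E^v(\sigma)-\int_B(T\cdot\nu)(\sigma\cdot\nu)\geqslant\bigl(C_1^{-1}-C\varepsilon_0\bigr)\int_B\rho^{-a}(\Gamma^2+\theta^2).$$
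Since $\rho\leqslant2$, it remains only to choose $\varepsilon_0$ with $C\varepsilon_0<C_1^{-1}$. $\square$

## 4. Almost Harmonic Sections

We now choose $\Lambda=\Lambda(r,y)$ so that $Z=\{0\}\times K$ and $T$ vanishes to infinite order along $Z$.

**Lemma 4.1.** *Where $\Lambda\equiv0$ and $r>0$ we have $T=0$. Where $\Lambda=e^U$, with $U=U(r,y)$, we have $T=-2\sigma^4\,\mathcal M(U)\,P_\sigma e_4$, where $\sigma^4=\Lambda/\rho$ and:*
$$\mathcal M(U)=\Delta U+\frac{e^{2U}-r^2}{e^{2U}+r^2}\Bigl(\frac{2U_r}r-|\nabla U|^2\Bigr).$$

*Note.* Our sign convention is $\Delta=\sum_\alpha\partial_\alpha^2$.

*Proof.* Write $\sigma=(\omega\sin s,\cos s)$, with $\omega=x/r$ and $s=s(r,y)$. By (2-1) the energy density is $|\nabla s|^2+(1-\cos^4s)/r^2$. By $SO(3)$-equivariance $T$ is a multiple of $(\omega\cos s,-\sin s)$, and so:
$$T=\Bigl(-2\Delta s+\frac{4\cos^3s\,\sin s}{r^2}\Bigr)(\omega\cos s,-\sin s).$$
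This vanishes when $s\equiv\pi/2$. If $\Lambda=e^U$ then $\log\tan s=\log r-U$, and therefore:
$$\Delta s=\sin s\cos s\,\Bigl(\frac1{r^2}-\Delta U+\cos2s\,\Bigl(\frac1{r^2}-\frac{2U_r}r+|\nabla U|^2\Bigr)\Bigr).$$
Now use $1+\cos2s=2\cos^2s$ and $\sin s\,(\omega\cos s,-\sin s)=-P_\sigma e_4$. The formula extends to $r=0$ by continuity. $\square$

Choose a smooth function $\delta\colon\mathbb R^{n-3}\to[0,1]$ whose zero set is $K$ and each of whose derivatives is bounded. For a parameter $\tau\geqslant2$ and $y\notin K$ define:
$$\kappa=\tau+1/\delta,\qquad\lambda=e^{-\kappa^2},\qquad R=\sqrt{r^2+\lambda^2}.$$
We work in the region:
$$\Omega=\{(x,y):y\notin K,\ r<e^{-\kappa(y)}\},$$
on which $R\leqslant2e^{-\kappa}<1$. In this section constants may depend on $\delta$, but *never on $\tau$*.

**Definition.** A family of smooth functions $f(r,y)$ on $\Omega$, indexed by $\tau$, belongs to $\mathcal S^m$ if for all $i,j\geqslant0$ there is a constant $C$ such that:
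$$|\nabla_x^i\nabla_y^jf|\leqslant C\kappa^CR^{m-i}.$$
We write $\mathcal S^\infty=\bigcap_m\mathcal S^m$.

**Remark 4.2.** Since $|\nabla^j\kappa|\leqslant C\kappa^{j+1}$, we have $\kappa\in\mathcal S^0$, $\lambda\in\mathcal S^1$, $r^2\in\mathcal S^2$ and $R^m\in\mathcal S^m$. Moreover $\mathcal S^m\mathcal S^{m'}\subset\mathcal S^{m+m'}$. Since $\kappa\leqslant\log(2/R)$, the elements of $\mathcal S^m$ are bounded when $m>0$.

The leading part of the linearization of $\mathcal M$ at $\log\lambda$ is:
$$\mathcal LV=\Delta_xV+2\,\frac{\lambda^2-r^2}{R^2}\,\frac{V_r}r=\frac{R^4}{r^4}\,\partial_r\Bigl(\frac{r^4}{R^4}V_r\Bigr).$$

**Lemma 4.3.** *Suppose $m\geqslant0$.*

(i) *If $V\in\mathcal S^{m+2}$ then $V_r/r\in\mathcal S^m$ and $\mathcal LV\in\mathcal S^m$.*

(ii) *If $f\in\mathcal S^m$ then $\mathcal LV=f$ has a solution $V\in\mathcal S^{m+2}$.*

*Proof.* For $0\leqslant t\leqslant1$ we have $tR(x,y)\leqslant R(tx,y)\leqslant R(x,y)$. Hence, if $l\geqslant0$ and $g\in\mathcal S^{m-l}$:
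$$\bigl|\nabla_x^i\nabla_y^j\bigl(t^lg(tx,y)\bigr)\bigr|\leqslant C\kappa^Ct^{l+i}R(tx,y)^{m-l-i}\leqslant C\kappa^CR(x,y)^{m-l-i}.$$
Thus $t^lg(tx,y)$ is bounded in $\mathcal S^{m-l}$, uniformly in $t$.

(i) Apply this with $l=0$ to the identity $V_r/r=\int_0^1t^2(\Delta_xV)(tx,y)\,dt$.

(ii) Define:
$$p=R^4\int_0^1t^4(R^{-4}f)(tx,y)\,dt,\qquad V=r^2\int_0^1t\,p(tx,y)\,dt.$$
Taking $l=4$ shows that $p\in\mathcal S^m$, and then $l=0$ shows that $V\in\mathcal S^{m+2}$. Finally $V_r=rp$ and $\partial_r(r^5R^{-4}p)=r^4R^{-4}f$. $\square$

**Lemma 4.4.** *There exists $V\in\mathcal S^2$ such that $\mathcal M(\log\lambda+V)\in\mathcal S^\infty$.*

*Proof.* Write $\mathcal M(\log\lambda+V)=\mathcal LV+\mathcal R(V)$, where:
$$\mathcal R(V)=\Delta_y(V-\kappa^2)+2(\gamma_V-\gamma_0)\frac{V_r}r-\gamma_V\,|\nabla(V-\kappa^2)|^2,\qquad\gamma_V=\frac{\lambda^2e^{2V}-r^2}{\lambda^2e^{2V}+r^2}.$$
Note that $\gamma_V$ is a smooth function of $V$ and of $\lambda^2/R^2\in[0,1]$. Suppose $V,\tilde V\in\mathcal S^2$ and $V-\tilde V\in\mathcal S^m$, with $m\geqslant2$. Then $\gamma_V\in\mathcal S^0$, $\gamma_V-\gamma_0\in\mathcal S^2$ and $\gamma_V-\gamma_{\tilde V}\in\mathcal S^m$. By Lemma 4.3 (i) and the product rule:
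$$\mathcal R(V)-\mathcal R(\tilde V)\in\mathcal S^m. \tag{4-1}$$

We construct $V_j\in\mathcal S^{2j}$ whose partial sums $V^{(j)}=V_1+\dots+V_j$ satisfy:
$$\mathcal M(\log\lambda+V^{(j)})\in\mathcal S^{2j}.$$
For $j=0$ this says $\mathcal R(0)\in\mathcal S^0$, which is clear. Given $V^{(j)}$, use Lemma 4.3 (ii) to solve $\mathcal LV_{j+1}=-\mathcal M(\log\lambda+V^{(j)})$. The new error is $\mathcal R(V^{(j+1)})-\mathcal R(V^{(j)})$, which lies in $\mathcal S^{2j+2}$ by (4-1).

The series is summed by Borel's method. Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,\infty)$. Put $\chi_j=1-\chi(\kappa/\kappa_j)$; these functions are bounded in $\mathcal S^0$ uniformly in $\kappa_j\geqslant1$. Since $\kappa^CR\leqslant2\kappa^Ce^{-\kappa}\to0$ as $\kappa\to\infty$, we may choose $\kappa_j\to\infty$, independently of $\tau$, so that:
$$|\nabla_x^i\nabla_y^l(\chi_jV_j)|\leqslant2^{-j}R^{2j-1-i}\qquad\text{for }i+l\leqslant j. \tag{4-2}$$
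The sum $V=\sum_j\chi_jV_j$ is locally finite on $\Omega$. Each $(1-\chi_j)V_j$ lies in $\mathcal S^\infty$, because $R\geqslant e^{-\kappa_j^2}$ on its support. Together with (4-2) this shows that $V-V^{(j)}\in\mathcal S^{2j+2}$ for all $j\geqslant0$. By Lemma 4.3 (i) and (4-1), $\mathcal M(\log\lambda+V)\in\mathcal S^{2j}$ for all $j$. $\square$

**Theorem 4.5.** *Let $\Lambda=\chi(re^\kappa)\,\lambda e^V$ on $\Omega$, and $\Lambda=0$ elsewhere, and define $\sigma$ by (3-1). Then:*

(a) *$Z=\{0\}\times K$, and $\sigma$ is smooth off $Z$. For each $z_0\in Z$, the maps $\sigma(z_0+tz)$ converge in $W^{1,2}_{\rm loc}$ to $\sigma_0=(x/r,0)$ as $t\to0$.*

(b) *The functions $T\otimes\sigma$ and $T\cdot\partial_\alpha\sigma$, extended by zero on $Z$, are smooth on $\mathbb R^n$, and tend to $0$ in every $C^j$ norm as $\tau\to\infty$.*

(c) *For all large $\tau$, the hypotheses of Theorem 3.4 hold.*

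*Proof.* Divide $\Omega$ into the inner part $\{r<\frac13e^{-\kappa}\}$ and the remaining outer part. On the inner part $\Lambda$ is comparable to $\lambda$, because $V$ is bounded. On the outer part $r$ and $R$ are comparable to $e^{-\kappa}$, and for each $j$:
$$|\nabla^j\Lambda|\leqslant Ce^{-\kappa^2+C\kappa}. \tag{4-3}$$
Hence throughout $\Omega$ the functions $\rho$ and $R$ are comparable, $\Lambda\in\mathcal S^1$, and:
$$|\nabla^j\sigma|\leqslant C\kappa^CR^{-j},\qquad\Lambda+|\nabla\Lambda|\leqslant Ce^{-\kappa^2+C\kappa}. \tag{4-4}$$
Since $\kappa\to\infty$ as $y$ approaches $K$, the support of $\Lambda$ lies in $\Omega\cup(\{0\}\times K)$. Thus $\Lambda$ is smooth off $\{0\}\times K$, and it is Lipschitz on $\mathbb R^n$ by (4-4).

(a) We have $\Lambda(0,y)>0$ exactly when $y\notin K$, which identifies $Z$. If $y_0\in K$ then $e^{-\kappa(y)}\leqslant e^{-1/(C|y-y_0|)}$. So on any compact subset of $\{x\neq0\}$ the rescaled maps equal $\sigma_0$ once $t$ is small. Their gradients are bounded by $C/r$, and dominated convergence applies.

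(b) On the inner part, every derivative of $T$ is $O(R^m)$ for every $m$, by Lemmas 4.1 and 4.4 and by (4-4). The same holds on the outer part by (4-3), since $T$ is a polynomial in $\sigma,\nabla\sigma,\nabla^2\sigma$ which vanishes for $\sigma_0$. Off the support of $\Lambda$ we have $T=0$.

By (4-4), it follows that every derivative of $T\otimes\sigma$ and of $T\cdot\partial_\alpha\sigma$ is $O(\rho^m)$ for every $m$, uniformly in $\tau$. Since $\rho$ is Lipschitz and vanishes on $Z$, the extensions by zero are smooth. Since $\rho\leqslant Ce^{-\tau}$ on $\Omega$, their $C^j$ norms tend to $0$.

(c) By (4-4), $\Lambda\leqslant1$ and $|\nabla\Lambda|\leqslant1$ for large $\tau$, and $T$ is bounded by (b). On the inner part:
$$|\nabla_x\Lambda|=\Lambda|\nabla_xV|\leqslant C\kappa^CR^2,\qquad|\nabla\Lambda|^2\leqslant C\kappa^CR^2 .$$
With (4-3) this gives $\mu\leqslant C\kappa^C$ on all of $\Omega$. Therefore $\rho^a\mu\leqslant C\kappa^Ce^{-a\kappa}$, which is at most $\varepsilon_0$ for large $\tau$ because $\kappa\geqslant\tau$. Off $\Omega\cup Z$ we have $\mu=0$. $\square$

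## 5. Main Theorems

It remains to choose the metric on the total space. We keep the fibre metric $k$ and perturb the horizontal metric by two terms. The first removes the vertical tension of the section. The second removes its horizontal tension, by making the stress-energy tensor [1] divergence-free.

Let $\sigma$ be as in Theorem 4.5, and define:
$$W(z,\nu)=-\bigl(T(z)\cdot\nu\bigr)\bigl(\sigma(z)\cdot\nu\bigr),\qquad\Xi_\alpha=T\cdot\partial_\alpha\sigma .$$
By Theorem 4.5 (b), $W$ is smooth on $\mathbb R^n\times S^3$ and $\Xi$ is a smooth vector field on $\mathbb R^n$. Moreover $W$ is even in $\nu$. Since $T\cdot\sigma=0$, we have off $Z$:
$$W(z,\sigma(z))=0,\qquad(\nabla_zW)(z,\sigma(z))=\Xi(z). \tag{5-1}$$

Fix a smooth function $\zeta$ supported in $\{|z|<3\}$ and equal to $1$ on $\{|z|\leqslant2\}$. Let $X$ be the solution of $\Delta X=\frac12\zeta\,\Xi$ given by the Newtonian potential, and put $\Sigma=\nabla X+(\nabla X)^{\mathsf t}$. Then on $B$:
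$$2\operatorname{div}\Sigma-\nabla\operatorname{tr}\Sigma=2\Delta X=\Xi. \tag{5-2}$$
The symmetric matrix function:
$$\Theta(z,\nu)=\zeta(z)\Bigl(\Sigma(z)+\frac1nW(z,\nu)\,\mathrm{Id}\Bigr)$$
extends periodically in $z$ to a smooth function on $\mathbb T^n\times S^3$. We define:
$$h_\tau=h_0+\sum_{\alpha,\beta=1}^n\Theta_{\alpha\beta}(z,\nu)\,dz^\alpha dz^\beta .$$
By Theorem 4.5 (b), $h_\tau\to h_0$ in $C^\infty$ as $\tau\to\infty$. In particular $h_\tau$ is a Riemannian metric for large $\tau$.

**Theorem 5.1.** *For all large $\tau$, the map $u(z)=(z,\sigma(z))$ is the unique minimizer of energy among maps $B\to(\mathbb T^n\times S^3,h_\tau)$ with its boundary values.*

*Proof.* Let $v=(\Phi,\nu)$ be any competitor; it need not be a section. Extend it by $u$ to the ball $2B$. A $W^{1,2}$ map from a ball to the circle has a real-valued $W^{1,2}$ lift [3], so we may regard $\Phi$ as $\mathbb R^n$-valued. On the annulus $2B\smallsetminus\overline B$ the $W^{1,2}$ function $\Phi-z$ is lattice-valued, hence constant, and we take the constant to be $0$. Thus $\Phi=z+\psi$ with $\psi\in W^{1,2}_0(B,\mathbb R^n)$.

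Let $\varepsilon=\|\Theta\|_{C^2}$. The horizontal part of the energy density of $v$ is:
$$n+2\operatorname{div}\psi+|\nabla\psi|^2+\operatorname{tr}\Theta(z+\psi,\nu)+2\,\Theta(z+\psi,\nu):\nabla\psi+O\bigl(\varepsilon|\nabla\psi|^2\bigr),$$
where the colon denotes the inner product of matrices. By Taylor's theorem, the two terms involving $\Theta$ equal:
$$\operatorname{tr}\Theta(z,\nu)+(\nabla_z\operatorname{tr}\Theta)(z,\nu)\cdot\psi+2\,\Theta(z,\nu):\nabla\psi+O\bigl(\varepsilon(|\psi|^2+|\nabla\psi|^2)\bigr).$$
Now $\Theta$ is even in $\nu$, and $\min|\nu\pm\sigma|\leqslant\sqrt2\,\theta$. So in the two terms linear in $\psi$ we may replace $\nu$ by $\sigma$, with error $O(\varepsilon\theta(|\psi|+|\nabla\psi|))$. By (5-1) and (5-2) their integral is then:
$$\int_B\bigl((\nabla\operatorname{tr}\Sigma+\Xi)\cdot\psi+2\,\Sigma:\nabla\psi\bigr)=0 .$$
Furthermore $\int_B\operatorname{div}\psi=0$, and $\operatorname{tr}\Theta(z,\nu)-\operatorname{tr}\Theta(z,\sigma)=W(z,\nu)$ on $B$. By the Poincaré inequality, followed by Theorems 3.4 and 4.5 (c):
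$$\begin{aligned}E(v)-E(u)&\geqslant\int_B|\nabla\psi|^2+\Bigl(E^v(\nu)-E^v(\sigma)+\int_BW(z,\nu)\Bigr)-C\varepsilon\int_B\bigl(|\nabla\psi|^2+\theta^2\bigr)\\&\geqslant(1-C\varepsilon)\int_B|\nabla\psi|^2+(c_0-C\varepsilon)\int_B\theta^2 .\end{aligned}$$
Here $C$ and $c_0$ depend only on $n$, so both coefficients are positive for large $\tau$. Hence $E(v)\geqslant E(u)$.

If equality holds then $\psi=0$ and $\nu\cdot\sigma=\pm1$ almost everywhere. But $\nu\cdot\sigma\in W^{1,2}(2B)$ and equals $1$ outside $B$. Therefore $\nu=\sigma$. $\square$

*Proof of Theorem A.* Take $h=h_\tau$ with $\tau$ large. Part (a) is Theorem 5.1. By Theorem 4.5 (a), $u$ is smooth off $Z=\{0\}\times K$, and its rescalings at any point of $Z$ converge to the map in (c). That map is not constant, so every point of $B\cap Z$ is singular. This proves (b) and (c). If $K$ lies in the open unit ball then $Z$ does not meet $\partial B$, and the boundary values are smooth. $\square$

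*Proof of Theorem B.* Write $S=S_1\cup\dots\cup S_m$, with $S_j$ relatively closed in $B$ and contained in an affine $(n-3)$-plane. Choose a ball $B_j\supset B$ centred on that plane. After a similarity of $\mathbb R^n$, Theorem A provides a minimizer $u_j\colon B_j\to N_j$ with singular set $B_j\cap\overline{S_j}$. Its restriction to $B$ is minimizing, with singular set $S_j$. Energy is additive for Riemannian products, so $(u_1,\dots,u_m)\colon B\to N_1\times\dots\times N_m$ is minimizing. Its singular set is $S$. $\square$

## 6. Examples: Singular Sets of Minimizers

In Examples 6.1–6.3 we take $K$ inside the open unit ball, so that the minimizer has smooth boundary values.

**Example 6.1.** For each $d\in[0,n-3]$ there is a Cantor set $K\subset\mathbb R^{n-3}$ of Hausdorff dimension $d$. Hence every real number permitted by the theorem of Schoen and Uhlenbeck is the dimension of the singular set of a minimizer.

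**Example 6.2.** Let $K$ be a Cantor set of positive Lebesgue measure. Then $\operatorname{sing}u$ has positive $(n-3)$-dimensional measure but contains no arc. So for smooth targets the rectifiability theorem of [12] cannot be strengthened to say that the singular set is a submanifold outside a set of $(n-3)$-measure zero.

**Example 6.3.** Let $n=4$ and $K=\{0\}\cup\{1/j:j\geqslant2\}$. Then $u$ has infinitely many isolated singular points, accumulating at the centre of $B$. At each of them the tangent map is singular along an entire line.

**Example 6.4.** By Theorem B, every compact polyhedron in $B$ of dimension at most $n-3$ is the singular set of a minimizer. When $n=4$ this includes every finite graph with straight edges, and in particular a segment with both endpoints in the interior of $B$.
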